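\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\parskip\smallskipamount
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\vep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}
\numberwithin{equation}{section}
\title[Exact tail asymptotics in $\beta$-ensembles]{Exact tail asymptotics in $\beta$-ensembles and applications to the Tracy--Widom $\beta$ distribution}
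\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Baslingker, Basu, Bhattacharjee and Krishnapur showed that, on the logarithmic scale, the largest eigenvalue of the Hermite and Laguerre $\beta$-ensembles has the tails of the Tracy--Widom $\beta$ distribution. Their results restrict $\beta$, the aspect ratio and the size of the deviation. We remove these restrictions and determine the probabilities themselves. For every $\beta>0$ we give explicit formulas for both tails, at distance $t$ from the edge in Tracy--Widom units, with relative error $O(t^{-3/2}+n^{-1})$. They hold uniformly in the aspect ratio and throughout the moderate and large deviation regimes.

As an application we obtain both tails of the Tracy--Widom $\beta$ distribution, including the constant factors, for every $\beta>0$, and show that they have complete asymptotic expansions. The formulas are those predicted by Borot, Eynard, Majumdar and Nadal for the left tail, and by Forrester and by Borot and Nadal for the right tail.
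\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statements of main results}
The Hermite and Laguerre $\beta$-ensembles extend the eigenvalue laws of Gaussian and Wishart matrices to all $\beta>0$. Ram\'irez, Rider and Vir\'ag \cite{RRV} proved that their largest points have a common limit law $TW_\beta$. Many applications need tail probabilities at finite size, about which a limit theorem says nothing. Estimates with the correct constants in the exponents were obtained by Baslingker, Basu, Bhattacharjee and Krishnapur \cite{BBBK} in part of the moderate deviation regime, and were used there to prove laws of the iterated logarithm in last passage percolation.

This paper finds the two tail probabilities up to a factor $1+o(1)$, for all $\beta>0$, all aspect ratios and all deviations beyond the Tracy--Widom window (Theorems \ref{t:right} and \ref{t:left}). To our knowledge, asymptotics of this precision were not known for general $\beta$ even for the limit law.

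\subsection{Tail asymptotics in Hermite and Laguerre $\beta$-ensembles}
Let $\beta>0$, let $n\ge2$ be an integer and let $m>n-1$ be real. The Hermite and Laguerre ensembles are the laws of $\la_1\ge\dots\ge\la_n$, in $\R$ and $(0,\infty)$ respectively, with densities proportional to
\[
\prod_{i}e^{-\frac\beta4\la_i^2}\prod_{i<j}|\la_i-\la_j|^\beta
\qquad\text{and}\qquad
\prod_{i}\la_i^{\frac\beta2(m-n+1)-1}e^{-\frac\beta2\la_i}\prod_{i<j}|\la_i-\la_j|^\beta .
\]
To treat them together, put
\[
\la_\pm=\pm2\sqrt n,\quad\sigma(z)=1\quad\text{(Hermite)},\qquad
\la_\pm=(\sqrt m\pm\sqrt n)^2,\quad\sigma(z)=z\quad\text{(Laguerre)},
\]
and in both cases
\[
h=\frac\beta2,\qquad \nu=h+\frac1h-3,\qquad \Delta=\la_+-\la_-,\qquad \omega=\Big(\frac{4\sigma(\la_+)^2}{\Delta}\Big)^{1/3}.
\]
Thus $\omega$ is $n^{-1/6}$ or $(mn)^{-1/6}(\sqrt m+\sqrt n)^{4/3}$. By \cite{RRV}, as $n\to\infty$ and $t\to\infty$ respectively,
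\begin{equation}\label{e:RRV}
\frac{\la_1-\la_+}{\omega}\Longrightarrow TW_\beta,\qquad
\log\P(TW_\beta>t)\sim-\frac{2\beta}3t^{3/2},\quad \log\P(TW_\beta<-t)\sim-\frac\beta{24}t^3 .
\end{equation}

We recall what is known about deviations of $\la_1$ of size $t\omega$. The exponents $3/2$ and $3$ at finite $n$ are due to \cite{LR10,BGHK21}. The constants in \eqref{e:RRV} were obtained in \cite{BBBK}, for bounded $m/n$. The left tail is treated there for $t\le n^{1/6-\delta}$ (upper bound) and $t\le n^{1/9-\delta}$ (lower bound), the expected range being $t\ll n^{2/3}$. The right tail upper bound needs $\beta\ge1$, and $\beta\ge2$ for general $(m,n)$. Since then, Baslingker \cite{B26} has proved the Laguerre right tail upper bound for $\beta\ge1$ and fixed $m/n$, and Bao and Xu \cite[Appendix A]{BX26} a Hermite one for $\beta<1$. McKeown and Nakajima \cite[Appendix C]{MN26} reach the full range for the left tail in the exactly solvable setting of exponential last passage percolation. All of these give the leading term of the logarithm of the probability. So do the left tail large deviation results of \cite{DM06,VMB07}, for which see Wang and Zeng \cite{WZ26}.

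More precise results are of three kinds. For $\beta=2$, Riemann--Hilbert methods give uniform asymptotics at finite $n$; see \cite{EKS16} for the right tail and \cite{DIK08} for the left tail of a Laguerre ensemble. For the limit law, both tails are known with their constants when $\beta=1,2,4$ \cite{DIK08,BBD08}, and Dumaz and Vir\'ag \cite{DV13} found the right tail for all $\beta$ up to a factor $t^{o(1)}$. Finally, at a fixed macroscopic distance from the edge there are $1/n$ expansions for general $\beta$ \cite{BEMN,F12,BN12}, whose rigorous basis is the work of Borot and Guionnet \cite{BG13}. The papers \cite{BEMN,F12,BN12} predicted the tails of $TW_\beta$ by extrapolating these expansions to the edge.

For $x>\la_+$ define
\begin{gather*}
S(x)=\sqrt{(x-\la_+)(x-\la_-)},\qquad u(x)=\frac{2x-\la_+-\la_-+2S(x)}{\Delta},\qquad I_+(x)=\int_{\la_+}^x\frac{S(y)}{\sigma(y)}\,dy,\\
\Phi_+(x)=\frac{\Gamma(h)}{2\pi}\Big(\frac{\Delta\,\sigma(x)}{4h\,S(x)^3}\Big)^{h}u(x)^{h-1}e^{-hI_+(x)} .
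\end{gather*}

\begin{theorem}[Right tail]\label{t:right}
For every $\beta>0$ there are $t_0$ and $C$, depending only on $\beta$, such that in both ensembles, for all $n\ge2$, $m>n-1$ and $x=\la_++t\omega$ with $t\ge t_0$,
\[
\Big|\log\frac{\P(\la_1\ge x)}{\Phi_+(x)}\Big|\le C\big(t^{-3/2}+n^{-1}\big).
\]
\end{theorem}

Now let $x<\la_+$, with $x>0$ in the Laguerre case. Put
\[
q(z)=\tfrac14(\la_+-z)(z-\la_-),\qquad K(x)=\max_{z>x}\frac{(z-x)q(z)}{\sigma(z)} .
\]
The function being maximised is strictly log-concave where it is positive, so it has a unique maximiser $c=c(x)\in(x,\la_+)$, which is smooth in $x$. In the Hermite case $c=\frac13(x+\sqrt{x^2+12n})$. Define
\begin{gather*}
a=x+\la_++\la_--2c,\qquad \gamma=\sqrt{\frac{c-x}{c-a}},\qquad \Xi=\frac{(c-x)^3(c-a)(x-a)^4\sigma(c)^2}{\Delta^4\sigma(x)^4},\\
I_-(x)=\int_x^{\la_+}\frac{K(y)}{\sigma(y)}\,dy,\qquad J(x)=\int_x^{\la_+}\frac{c(y)-y}{\sigma(y)}\Big(\frac1{\gamma(y)}-1\Big)dy,\\
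\Phi_-(x)=e^{\chi_\beta}\,\Xi^{\nu/24}\Big(\frac{1+\gamma}2\Big)^{\nu+1}\exp\Big(-hI_-(x)+\frac{h-1}2J(x)\Big).
\end{gather*}
Here $\chi_\beta=\lim_{k\to\infty}\big(\sum_{j=0}^{k-1}\log\Gamma(1+hj)-G(k)\big)$, with
\[
G(y)=\frac{hy^2}2\Big(\log(hy)-\frac32\Big)+\frac{(1-h)y}2\big(\log(hy)-1\big)+\frac y2\log2\pi+\frac\nu{12}\log y .
\]
The limit exists because Stirling's series gives
\begin{equation}\label{e:stirling}
G(y+1)-G(y)=\log\Gamma(1+hy)+O(y^{-2}),\qquad y\ge1 .
\end{equation}

\begin{theorem}[Left tail]\label{t:left}
For every $\beta>0$ there are $t_0$ and $C$, depending only on $\beta$, such that in both ensembles, for all $n\ge2$, $m>n-1$ and $x=\la_+-t\omega$ with $t\ge t_0$ (and $x>0$ in the Laguerre case),
\[
\Big|\log\frac{\P(\la_1\le x)}{\Phi_-(x)}\Big|\le C\big(t^{-3/2}+n^{-1}\big).
\]
\end{theorem}

The formulas simplify for moderate deviations. Let
\begin{align*}
F_+(t)&=\frac{\Gamma(\beta/2)}{2\pi(4\beta)^{\beta/2}}\;t^{-3\beta/4}\exp\Big(-\frac{2\beta}3t^{3/2}\Big),\\
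F_-(t)&=\tau_\beta\;t^{\nu/8}\exp\Big(-\frac\beta{24}t^3+\frac{\beta-2}{3\sqrt2}t^{3/2}\Big),\qquad \tau_\beta=2^{-1-25\nu/24}e^{\chi_\beta}.
\end{align*}

\begin{corollary}\label{c:moderate}
There is $\vep_0>0$ such that in both ensembles, for every $\beta>0$, $m>n-1$ and $t_0\le t\le\vep_0n^{2/3}$,
\begin{align*}
\P(\la_1\ge\la_++t\omega)&=F_+(t)\exp O\big(t^{-3/2}+t^{5/2}n^{-2/3}\big),\\
\P(\la_1\le\la_+-t\omega)&=F_-(t)\exp O\big(t^{-3/2}+t^2n^{-1/3}+t^4n^{-2/3}\big),
\end{align*}
with constants depending only on $\beta$. In particular, given $\vep>0$, there are $t_1,\vep_1>0$ depending only on $\vep$ and $\beta$ such that for $t_1\le t\le\vep_1n^{2/3}$ the two probabilities lie between $\exp(-\frac{2\beta}3(1\pm\vep)t^{3/2})$ and between $\exp(-\frac\beta{24}(1\pm\vep)t^3)$ respectively.
\end{corollary}

The last assertion contains the $\beta$-ensemble theorems of \cite{BBBK}, with no restriction on $\beta$ or $m/n$ and in the whole expected range of $t$.

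\subsection{Applications: the Tracy--Widom $\beta$ distribution and last passage percolation}
Since the errors above are uniform in $n$, they survive the limit $n\to\infty$. The method also yields the later terms.

\begin{theorem}\label{t:TW}
For every $\beta>0$ there are real numbers $\alpha_j^\pm$ such that for every $k\ge1$, as $t\to\infty$,
\[
\P(\pm TW_\beta>t)=F_\pm(t)\exp\Big(\sum_{j=1}^{k-1}\alpha_j^\pm t^{-3j/2}+O(t^{-3k/2})\Big).
\]
\end{theorem}

The function $F_+$ is the prediction of \cite{F12,BN12}. The function $F_-$ is that of \cite{BEMN}; in \cite{BN12} its constant is written in terms of a double zeta function. One has $\tau_1=2^{-11/48}e^{\zeta'(-1)/2}$ and $\tau_2=2^{1/24}e^{\zeta'(-1)}$, as in \cite{DIK08,BBD08}. Our proof gives a recursion for the $\alpha_j^\pm$, but we do not study their dependence on $\beta$.

\begin{remark}
The error $t^{-3/2}$ in Theorems \ref{t:right} and \ref{t:left} cannot be improved in general, because $\alpha_1^\pm\ne0$ for $\beta=1$ \cite{BBD08}. Corollary \ref{c:moderate} and Theorem \ref{t:TW} show that the ratio of the finite size tail to the Tracy--Widom tail tends to $1$ for $1\ll t\ll n^{4/15}$ on the right and for $1\ll t\ll n^{1/6}$ on the left.
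\end{remark}

In last passage percolation with Exp$(1)$ weights, the passage time from $(1,1)$ to $(m,n)$, $m\ge n$, has the law of the Laguerre $\la_1$ with $\beta=2$ \cite[Proposition 1.4]{J00}. The point-to-line passage time $T_n^{\rm line}$ over paths with $2n-1$ vertices has the law of $\la_1/2$ with $\beta=1$ and parameters $(2n-1,2n)$ \cite[Proposition 1.3]{BGHK21}. So Theorems \ref{t:right} and \ref{t:left} give the exact tails of both, the first uniformly in the direction. For example, for $1\ll t\ll n^{1/6}$, Corollary \ref{c:moderate} at $2^{2/3}t+O(n^{-1/3})$ gives
\[
\P\big(T_n^{\rm line}\le4n-2^{4/3}tn^{1/3}\big)\sim2^{-13/48}e^{\zeta'(-1)/2}\,t^{-1/16}\exp\Big(-\frac{t^3}6-\frac{\sqrt2}3t^{3/2}\Big).
\]

\subsection{Outline of the proofs}
We work with the Laguerre ensemble, uniformly in $m$, and obtain the Hermite case by letting $m\to\infty$. For each tail, loop equations give a logarithmic derivative in $x$ up to an integrable error. We integrate it from $x=\infty$ or $x=0$, where Selberg's integral supplies the constant. This plan is that of \cite{BEMN,BN12}, and \cite{DIK08} also integrates from the far end. The difficulty is to control the error all the way to the edge, with no logarithmic loss.

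\subsubsection{\textbf{Right tails}} The density of $\la_1$ is a moment of a characteristic polynomial. We tilt the ensemble by a smoothed version of this polynomial and prove concentration of the Stieltjes transform under the tilt. The moment argument for this is adapted from Bourgade, Mody and Pain \cite{BMP22}.

\subsubsection{\textbf{Left tails}} We condition on $\la_1\le x$. The loop equation with a wall (as in \cite{BEMN,BG13}) contains $\sum\la_i$, which fluctuates too much to be useful near the edge. Subtracting the equations at two points removes this term, but leaves a quadratic equation with an unknown constant. The main new step, Lemma \ref{l:stability}, is that monotonicity of the Stieltjes transform determines the constant, given one sign condition. The FKG inequality and the right tail analysis supply that condition.

\subsection*{Organisation of this paper} Section \ref{s:prelim} collects the tools. Theorems \ref{t:right} and \ref{t:left} are proved in Sections \ref{s:right} and \ref{s:left}, and Corollary \ref{c:moderate} and Theorem \ref{t:TW} in Section \ref{s:TW}.

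\section{Loop equations and other preliminaries}\label{s:prelim}
Unless stated otherwise, $\P$ is the Laguerre law. We write $\P_x=\P(\,\cdot\mid\la_1\le x)$ and
\[
s=m+n,\qquad d=m-n,\qquad\kappa=1-1/h,\qquad\text{so that}\quad q(z)=nm-(z-s)^2/4 .
\]
Constants, including those in $O(\cdot)$, in $\asymp$ and in the phrase ``$t$ is large'', may depend on $\beta$, on exponents $p,k$, and on a fixed test polynomial. They never depend on $n$, $m$ or $x$. We write $\|\cdot\|_p$ for $L^p$ norms and $\varphi[w_0,\dots,w_j]$ for divided differences.

We use the FKG inequality in the following form \cite{KR80}. If a density on $\R^n$ satisfies $\pi(\la\vee\la')\pi(\la\wedge\la')\ge\pi(\la)\pi(\la')$, then bounded increasing functions are nonnegatively correlated. This applies to the ordered points under $\P$ and $\P_x$. Indeed, their densities are products of one-variable factors and of the factors $(\la_i-\la_j)_+^\beta$, $i<j$, and $y\mapsto y_+^\beta$ is log-concave.

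Define
\begin{equation}\label{e:TgL}
T(z)=\sum_i\frac{\la_i}{z-\la_i},\qquad g(z)=T(z)-\frac{z-s}2,\qquad L(z)=g(z)^2+q(z)+\kappa zT'(z),
\end{equation}
and the operators
\[
D_z=\sum_i\frac{z\la_i}{z-\la_i}\,\partial_i,\qquad D_{z,x}=\sum_i\frac{\la_i(x-\la_i)}{z-\la_i}\,\partial_i .
\]

\begin{lemma}\label{l:loop}
Let $F$ be a smooth, bounded, symmetric function with bounded gradient. Then
\begin{align}
\E[L(z)F]&=-h^{-1}\E[D_zF],&&z\notin\R,\label{e:loop}\\
\E_x\Big[\Big(\big(1-\tfrac xz\big)L(z)-nm+\sum_i\la_i\Big)F\Big]&=h^{-1}\E_x[D_{z,x}F],&&z\notin[0,x],\label{e:loopwall}\\
x\frac{d}{dx}\log\P(\la_1\le x)&=h\big(1-\tfrac xz\big)\E_xL(z),&&z\notin[0,x].\label{e:hazard}
\end{align}
\end{lemma}
\begin{proof}
Let $v$ be real, smooth and bounded, with bounded derivative and $v(0)=0$. Change variables by $\la_i\mapsto\la_i+\vep v(\la_i)$ and differentiate at $\vep=0$. This gives $\E[hB_vF+\sum v(\la_i)\partial_iF]=0$, where
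\[
hB_v=\sum_i\Big(v'(\la_i)+(hd+h-1)\frac{v(\la_i)}{\la_i}-hv(\la_i)\Big)+h\sum_{i\ne j}\frac{v(\la_i)-v(\la_j)}{\la_i-\la_j}.
\]
The same holds under $\P_x$ if $v(x)=0$, and for complex $v$ by linearity. For $v(\la)=z\la/(z-\la)$, the identities $\sum z/(z-\la_i)=T+n$ and $\sum z^2/(z-\la_i)^2=T+n-zT'$ give
\[
B_v=(T+n)(T+m)-zT+\kappa zT'=L(z).
\]
This proves \eqref{e:loop}. For $v(\la)=\la$ the expression $B_v$ equals $nm-\sum\la_i$. Since
$\frac{\la(x-\la)}{z-\la}=\la-(1-\frac xz)\frac{z\la}{z-\la}$, we get \eqref{e:loopwall}. Rescaling the integral over $[0,x]^n$ to $[0,1]^n$ shows that the left side of \eqref{e:hazard} is $h\,\E_x[nm-\sum\la_i]$. Now take $F=1$ in \eqref{e:loopwall}.
\end{proof}

For each tail we shall choose a centre $z_0$, a length $\ell\in(0,z_0)$ and a number $\gamma\in(0,1)$, and use the coordinate $z=z_0+\ell w$. The following notation is common to both tails:
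\begin{equation}\label{e:coords}
\begin{gathered}
\theta=\frac\ell{z_0},\qquad N=\frac{\theta\ell}{2\gamma},\qquad \zeta_i=\frac{\la_i-z_0}\ell,\qquad r_i=\frac{\la_i}{z_0}=1+\theta\zeta_i>0,\\
\varphi(w)=\theta T(z)=\sum_i\frac{r_i}{w-\zeta_i},\qquad f(w)=\theta g(z),\qquad R(w)=\sqrt{(1+w)(1+\gamma^2w)} .
\end{gathered}
\end{equation}
Note that $\varphi'=f'+\gamma N$. The number $N$ will be the large parameter.

We also need some facts about the functions in the theorems.

\begin{lemma}\label{l:det}
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item In the Laguerre case, for $0<x<\la_+$,
\begin{equation}\label{e:cubic}
4\big(zK(x)-(z-x)q(z)\big)=(z-c)^2(z-a).
\end{equation}
Moreover $c>s$, $a=xd^2/c^2\in[0,x)$, $c-x\ge(\la_+-x)/2$ and $c-a\ge\Delta/2$.
\item In both ensembles $\vep:=t\omega/\Delta\asymp tn^{-2/3}$. If $t\ge1$ and $\vep$ is below an absolute constant, then
\[
\log\frac{\Phi_+(\la_++t\omega)}{F_+(t)}=O\big(\sqrt\vep+\vep t^{3/2}\big),\qquad
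\log\frac{\Phi_-(\la_+-t\omega)}{F_-(t)}=O\big(\sqrt\vep\,t^{3/2}+\vep t^3\big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The left side of \eqref{e:cubic} is a monic cubic with a double zero at $c$. Its coefficient of $z^2$ shows that the third zero is $a$, and its constant term gives $c^2a=xd^2$. As $1-x/z$ is increasing in $z$, we have $q'(c)<0$, so $c>s>|d|$. The equation for the maximiser is
\begin{equation}\label{e:crit}
\frac1{\la_+-c}-\frac1{c-x}=\frac1{c-\la_-}-\frac{\sigma'(c)}{\sigma(c)}\ge0 .
\end{equation}
Hence $c-x\ge\la_+-c$, and $c-a=(c-x)+2(c-s)\ge\la_+-s=\Delta/2$.

(ii) We have $4\omega/\Delta=(n^{-1/2}+m^{-1/2})^{4/3}$, with $m=\infty$ in the Hermite case. For $|z-\la_+|\le t\omega$, the ratios $\sigma(z)/\sigma(\la_+)$ and $(z-\la_-)/\Delta$ are $1+O(\vep)$. Write $\approx$ for equality up to a factor $1+O(\vep)$. On the right we get $S^3\approx2\Delta\sigma(\la_+)t^{3/2}$, $I_+\approx\frac43t^{3/2}$ and $u=1+O(\sqrt\vep)$. On the left, \eqref{e:crit} gives $c-x\approx t\omega/2$, while $c-a\approx x-a\approx\Delta$. Therefore $\gamma=O(\sqrt\vep)$, $\Xi\approx t^3/2$, $I_-\approx t^3/12$ and $J=\frac{2\sqrt2}3t^{3/2}(1+O(\sqrt\vep))$. Substitute these into $\Phi_\pm$.
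\end{proof}

\section{Asymptotics for right tails}\label{s:right}
Let $x=\la_++t\omega$ with $t$ large. In \eqref{e:coords} take
\[
z_0=x,\qquad\ell=x-\la_+,\qquad\gamma^2=\frac\ell{\ell+\Delta},\qquad\text{so that}\quad N=\frac{\theta S(x)}2=\frac{\ell^{3/2}(\ell+\Delta)^{1/2}}{2(\la_++\ell)} .
\]
If $\ell\le\la_+$ then $2N\ge t^{3/2}$. Otherwise $2N\ge\ell/2\ge\max(t,n/2)$, because $\omega^3\ge4\la_+\ge8$. Also $N/\ell^{1/2}$ increases with $x$, and $N$ changes by a factor at most $4$ when $\ell$ is doubled. Thus, for $k>0$,
\begin{equation}\label{e:Nright}
N\ge t/2,\qquad N^{-1}\le C(t^{-3/2}+n^{-1}),\qquad\int_x^\infty\frac{dy}{\ell(y)N(y)^k}\le CN^{-k}.
\end{equation}
Put $f_0=-NR$, so that $f_0(w)^2=-\theta^2q(z)$, and put $\delta=f-f_0$. Let
\[
A(w)=\sum_i\frac{r_i}{|w-\zeta_i|^2},\qquad\cn=\#\{i:\zeta_i>-1/2\},\qquad\cg=\{\cn=0\}.
\]

Let $\P'$ be the Laguerre law with parameters $(n-1,m-1)$. Fix a smooth, positive, nonincreasing function $b$ that equals $-y$ for $y\le-1/2$ and is constant for $y\ge0$. Define
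\[
\Psi=\prod_{i=1}^{n-1}\big(\theta\,b(\zeta_i)\big)^\beta,\qquad M(x)=\E'\Psi,\qquad d\Q=\frac{\Psi}{M(x)}\,d\P' .
\]
Then $\Psi$ is decreasing, $0<\Psi\le1$, and $\Psi=\prod(1-\la_i/x)^\beta$ on $\cg$. Under $\Q$ we subtract $1$ in the definition of $T$, that is, $T(z)=\sum_{i<n}\la_i/(z-\la_i)-1$. The functions $g,L,\varphi,f$ are defined from this $T$ with the original $n$ and $m$, so the sum for $\varphi$ in \eqref{e:coords} acquires the constant $-\theta$. With this convention, \eqref{e:loop} for $\P'$ has $L(z)-z$ in place of $L(z)$.

Apply \eqref{e:loop} to $F$ under $\P$, and to $F\Psi$ under $\P'$. With $\cd_w=\theta^2D_z$ we obtain, under both $\P$ and $\Q$,
\begin{equation}\label{e:loopright}
\E\big[(f^2-f_0^2+\ce)(w)\,F\big]=-h^{-1}\E[\cd_wF],\qquad
\cd_w\varphi(w')=(1+\theta w)(1+\theta w')\,\varphi[w,w',w'].
\end{equation}
Here $\ce=\kappa(1+\theta w)\varphi'$ under $\P$, while under $\Q$
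\[
\ce(w)=(1+\theta w)\Big(\kappa\varphi'(w)-2\gamma N+2\sum_i\frac{b'(\zeta_i)}{b(\zeta_i)}\,\frac{r_i}{w-\zeta_i}\Big).
\]
On $\cg$ the last sum equals $\varphi[0,w]$. Since $|b'(y)/b(y)|\le C/(1+|y|)$, in both cases $|\ce|\le C(N+A)$ for $|w|\le1/4$.

\begin{proposition}\label{p:right}
Let $p,k\ge1$ and let $t$ be large. Under both $\P$ and $\Q$:
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item $\|f(w)\|_p+\|A(w)\|_p\le CN|\im w|^{-2}$ for nonreal $w$ with $|w|\le1/4$;
\item $\big\|\mathbf 1_\cg\sup_{|w|\le1/8}|\delta(w)|\big\|_p\le C$;
\item $\E\cn\le CN^{-k}$. This also holds under $\P'$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may take $p$ even. Let $|w|\le1/4$ and $y=\im w\ge N^{-2/3}$. At the point $w$ put $Z=f^2-f_0^2$ and $\Lambda=\min(|f-f_0|,|f+f_0|)$; these are bounded random variables. We have
\[
|f_0|\asymp N,\qquad-\im f_0\asymp Ny,\qquad-\im f\ge yA,\qquad|Z|\ge\Lambda\max(|f|,|f_0|).
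\]
Hence $A\le CN+\Lambda/y$ and $|f|\le CN+\Lambda$, which give
\[
A\le C\Big(N+\frac{|Z|}{Ny}\Big),\qquad|f|A\le C\Big(N^2+\frac{|Z|}y\Big).
\]
Take $F=Z^{p/2-1}\bar Z^{p/2}$ in \eqref{e:loopright}. Since $|\cd_wZ|+|\cd_w\bar Z|\le C|f|A/y$, H\"older's inequality yields
\[
\|Z\|_p^2\le C\Big(\|N+A\|_p\|Z\|_p+\frac{\|fA\|_p}y\Big)\le C\Big(N\|Z\|_p+\frac{\|Z\|_p^2}{Ny}+\frac{N^2}y+\frac{\|Z\|_p}{y^2}\Big).
\]
Now $Ny\ge N^{1/3}$ is large and $y^{-2}\le Ny^{-1/2}$. So $\|Z\|_p\le CNy^{-1/2}$, and therefore
\begin{equation}\label{e:Lambda}
\|\Lambda\|_p\le Cy^{-1/2},\qquad\|A(w)\|_p\le CN\qquad(y\ge N^{-2/3}).
\end{equation}
The imaginary parts of $f$ and $f_0$ have the same sign, so $|f+f_0|\ge Ny/C$. It follows that $|\delta|\le C\Lambda/y$, and $\|\delta(w)\|_p\le Cy^{-3/2}$ in this range.

Let $w_0=\mathrm i/4$. For all $|w|\le1/4$ with $y>0$ we have $|w-\zeta_i|\ge y|w_0-\zeta_i|$. Hence $A(w)\le A(w_0)/y^2$ and $|\varphi(w)-\varphi(w_0)|\le A(w_0)/y$. This proves (i). It also gives $\|\delta(w)\|_p\le CN/y\le Cy^{-5/2}$ when $y<N^{-2/3}$. Thus $\|\delta(w)\|_p\le C|\im w|^{-3}$ on the whole circle $|w|=1/4$. On $\cg$ the function $\delta$ is analytic in $|w|<1/2$, and $|1-16w^2|=8|\im w|$ on the circle. Cauchy's formula for $(1-16w^2)^3\delta(w)$ proves (ii).

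For (iii), work first under $\P$ and take $y=N^{-2/3}$. The number of $i$ with $|\zeta_i|\le y$ is at most $4y^2A(\mathrm iy)$, so its $L^p$ norm is at most $CN^{-1/3}$ by \eqref{e:Lambda}. It is an integer, so its mean is at most $CN^{-p/3}$. Apply this with $x$ replaced by $x_0=x-\ell/2$ and by $x_{j+1}=x_j+\ell(x_j)N(x_j)^{-2/3}$, $j\ge0$. For $p\ge3k+2$, \eqref{e:Nright} gives
\[
\E\cn\le C\sum_jN(x_j)^{-p/3}\le C\int_{x_0}^\infty\frac{N(x')^{(2-p)/3}}{\ell(x')}\,dx'\le CN^{-k}.
\]
In the Dumitriu--Edelman model \cite{DE}, $\P$ is the law of the spectrum of $B^tB/\beta$, where $B$ is lower bidiagonal with independent entries $B_{ii}\sim\chi_{\beta(m-i+1)}$ and $B_{i+1,i}\sim\chi_{\beta(n-i)}$. Deleting the first row and column of $B^tB$ gives the model for $\P'$. By interlacing, $\E'\cn\le\E\cn$. Finally $\E_\Q\cn\le\E'\cn$ by FKG.
\end{proof}

We can now use the loop equation at real points. Let $\delta_j$ be the Taylor coefficients of $\delta$ at $0$, defined on $\cg$, and write $\langle F\rangle=\E_\Q[F\mathbf 1_\cg]$. For every polynomial $F$ in the $\delta_j$, every $k$ and $|w|\le1/8$,
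\begin{equation}\label{e:recright}
\langle\delta(w)F\rangle=\frac1{2NR(w)}\big\langle(\delta(w)^2+\ce(w))F+h^{-1}\cd_wF\big\rangle+O(N^{-k}).
\end{equation}
To see this, take $F=\delta(w_1)\cdots\delta(w_j)$ in \eqref{e:loopright}, with $w,w_1,\dots,w_j$ nonreal and of modulus $1/4$. By (i), (iii) and Cauchy--Schwarz, discarding $\cg^c$ costs $O(N^{-k})$ times a fixed negative power of $|\im w|\prod_l|\im w_l|$. What remains is analytic in each variable in the disc of radius $1/2$. Apply Cauchy's formula in each variable, with a power of $1-16w^2$ as above, and extract Taylor coefficients in $w_1,\dots,w_j$. Since $f^2-f_0^2=-2NR\delta+\delta^2$, this is \eqref{e:recright}.

Take $F=1$ and $w=0$. We have $\varphi'(0)=-N(1-\gamma)^2/2+\delta_1$, so (ii) gives
\begin{equation}\label{e:meanright}
\beta\langle\delta_0\rangle=(1-3h)\frac{1+\gamma^2}2+(h-1)\gamma+O(N^{-1}).
\end{equation}

\subsection{Laguerre ensemble}
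\begin{proof}[\textbf{Proof of Theorem \ref{t:right}}]
The integral of the Laguerre weight over $(0,\infty)^n$ is \cite{F10}
\begin{equation}\label{e:Z}
h^{-hnm}\prod_{j=1}^n\frac{\Gamma(h(d+j))\,\Gamma(1+hj)}{\Gamma(1+h)} .
\end{equation}
Hence $\la_1$ has density
\[
\rho(x)=\frac{h^{h(s-1)}\Gamma(h)}{\Gamma(hm)\Gamma(hn)}\,x^{h(s-1)-1}e^{-hx}\,\E'\prod_{i=1}^{n-1}\Big(1-\frac{\la_i}x\Big)_+^\beta .
\]
Let $\tilde\rho(x)$ be the same expression with the expectation replaced by $M(x)$. The two integrands are nonnegative and decreasing, and they agree on $\cg$. By FKG, the event $\cg$ carries at least a fraction $\P'(\cg)$ of either expectation. So for every $k$,
\begin{equation}\label{e:rhotilde}
\rho=\tilde\rho\,\big(1+O(N^{-k})\big).
\end{equation}

Next, $\ell\,\partial_x\log(\theta b(\zeta_i))=1-\theta-(1+\zeta_i)b'(\zeta_i)/b(\zeta_i)$. This is bounded, and it equals $-r_i/\zeta_i$ when $\zeta_i\le-1/2$. Let $X$ be its sum over $i$, minus $\theta+\theta(x-s)/2$. Then $X=f(0)$ on $\cg$, and always $|X-f(w_0)|\le C(N+A(w_0)+\cn)$. By Proposition \ref{p:right},
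\begin{equation}\label{e:dright}
\ell\,(\log\tilde\rho)'=\theta(h-1)+\beta\,\E_\Q X=\theta(h-1)-\beta N+\beta\langle\delta_0\rangle+O(N^{-k}).
\end{equation}
Let $\rho_0=hS\Phi_+/x$, a constant multiple of $(xu)^{h-1}S^{1-3h}e^{-hI_+}$. We have $\ell S'/S=(1+\gamma^2)/2$, $\ell u'/u=\ell/S=\gamma$ and $\ell I_+'=2N$. So \eqref{e:meanright} and \eqref{e:dright} say that
\[
\ell\,\big(\log(\tilde\rho/\rho_0)\big)'=O(N^{-1}).
\]

Let $x\to\infty$ with $n,m$ fixed. Then $M(x)\to1$ by bounded convergence. The substitution $x=s+\sqrt{nm}\,(u+1/u)$ gives
\[
I_+(x)=S-s\log u+d\log\frac{u\sqrt m+\sqrt n}{u\sqrt n+\sqrt m}=x-s\log x-s+n\log n+m\log m+o(1).
\]
Stirling's formula for $\Gamma(hm)\Gamma(hn)$ now shows that $\lim_{x\to\infty}\log(\tilde\rho/\rho_0)=O(1/n)$. Integrating from $\infty$ and using \eqref{e:Nright},
\begin{equation}\label{e:density}
\log(\tilde\rho/\rho_0)=O(N^{-1}+n^{-1}).
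\end{equation}
Finally, $-\Phi_+'/\Phi_+=(2hN+O(1))/\ell$, so $-\Phi_+'=\rho_0(1+O(N^{-1}))$. Thus $\rho=-\Phi_+'\exp O(N^{-1}+n^{-1})$. Integrate over $[x,\infty)$ and use \eqref{e:Nright}.
\end{proof}

\subsection{Hermite ensemble}\label{s:hermite}
Fix $n$ and $t$, and let $m\to\infty$. The matrix $(B^tB/\beta-m)/\sqrt m$ converges in law to the tridiagonal Hermite model of \cite{DE}. So $(\la_1-m)/\sqrt m$ converges to the Hermite $\la_1$, whose law is continuous. In the variable $(z-m)/\sqrt m$, the points $\la_\pm$ and $\la_+\pm t\omega$ converge to their Hermite counterparts, and $\sigma(z)/m\to1$ locally uniformly. Hence $u$, $I_+$ and $\Delta\sigma/S^3$ converge to theirs. Since $t_0$ and $C$ do not depend on $m$, the Hermite case of Theorem \ref{t:right} follows.\qed

\section{Asymptotics for left tails}\label{s:left}
Let $0<x=\la_+-t\omega$ with $t$ large. Expectations and norms in this section refer to $\P_x$. In \eqref{e:coords} take $z_0=c$, $\ell=c-x$, and $\gamma$ as in Theorem \ref{t:left}. The wall is at $w=-1$, so $\zeta_i\le-1$ for all $i$. Put $\eta=1-\theta=x/c$ and $\xi=1-\gamma^2$. By Lemma \ref{l:det}(i),
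\begin{equation}\label{e:Nleft}
\ell\ge\frac{t\omega}2,\qquad N=\frac{\ell^{3/2}(c-a)^{1/2}}{2c}\ge\frac{t^{3/2}}4,\qquad\xi=\frac{x-a}{c-a}\le\eta .
\end{equation}
We keep track of factors of $\eta$, since they make the error integrable at $x=0$. Define
\[
f_0(w)=-\frac{NwR(w)}{1+w},\qquad\delta=f-f_0,\qquad\Pi=\frac{1+w}{1+\theta w}(f^2-f_0^2),\qquad H=\Pi+\kappa(1+w)\varphi' .
\]
Identity \eqref{e:cubic} gives $(1-x/z)L(z)=K(x)+H(w)/\theta$. Put $\cd_w=\theta D_{z,x}$. Then \eqref{e:hazard}, and the difference of two instances of \eqref{e:loopwall}, become
\begin{gather}
x\frac d{dx}\log\P(\la_1\le x)=hK(x)+\frac h\theta\,\E_x\big[\delta(0)^2+\kappa\varphi'(0)\big],\label{e:dleft}\\
\E_x\big[(H(w)-H(0))F\big]=h^{-1}\E_x\big[(\cd_w-\cd_0)F\big].\label{e:loopleft}
\end{gather}
With $\psi(w)=(1+w)\varphi(w)$ we have
\begin{equation}\label{e:Dleft}
\cd_w\varphi(w')=(1+\theta w')\sum_i\frac{r_i(-1-\zeta_i)}{(w-\zeta_i)(w'-\zeta_i)^2}=-(1+\theta w')\,\psi[w,w',w'].
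\end{equation}

\begin{remark}
Identity \eqref{e:dleft} holds for all $x\in(0,\la_+)$, and its last term is nonnegative if $\beta\le2$. So in that case $\P(\la_1\le x)\le e^{-hI_-(x)}$, with no error term.
\end{remark}

Equation \eqref{e:loopleft} controls only the oscillation of $\Pi$. The next lemma, which is deterministic, shows that this is enough. Let
\[
U=|\delta(0)|+|\delta'(0)|,\qquad Y=\sup_{|w-1|\le5/4}|\Pi(w)-\Pi(0)|+f(2)_+^2 .
\]

\begin{lemma}\label{l:stability}
For every configuration with $\la_1\le x$, we have $U(N+U)\le CY$.
\end{lemma}
\begin{proof}
Functions written without an argument are evaluated at $0$, so that $\delta=f$ and $\delta'=f'+N$. The function $f$ is decreasing on $(-1,\infty)$, and $|f''|\le2|f'|$ because $\zeta_i\le-1$. By Cauchy's estimates, the quantities
\[
\Pi'=2ff'+\eta f^2,\qquad\tfrac12\Pi''=f'^2-N^2+ff''+2\eta ff'-\eta\theta f^2
\]
are both $O(Y)$.

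If $f\ge0$, there is $w_*\in[0,2]$ with $f(w_*)=f(2)_+$. Then $\Pi(w_*)\le3f(2)_+^2$, and so $f^2=\Pi(0)\le CY$. If $f<0$, both terms of $\Pi'$ are nonnegative. In either case $|ff'|+\eta f^2\le CY$. The formula for $\Pi''$ now gives $|\delta'|(N+|f'|)=|f'^2-N^2|\le CY$. Hence
\[
|\delta'|(N+|\delta'|)\le CY,\qquad N|f|\le|ff'|+|f\delta'|\le CY+C|f|\sqrt Y .
\]
It remains to show that $f^2\le CY$. We know this if $f\ge0$ or $\eta\ge1/2$. Otherwise $\theta>1/2$, and $T(c)\ge0$ gives $|f|\le\theta c/2\le\theta\ell\le2N$. Then $f^2\le2N|f|\le CY+C|f|\sqrt Y$, which suffices.
\end{proof}

\begin{proposition}\label{p:left}
There is an absolute constant $r>0$ such that for $p\ge1$ and large $t$,
\[
\Big\|\sup_{|w|\le r}|\delta(w)|\Big\|_p\le C\eta .
\]
\end{proposition}
\begin{proof}
We may take $p$ even. We first show that
\begin{equation}\label{e:sign}
\|f(2)_+^2\|_p\le C\eta .
\end{equation}
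Let $x'=x+3\ell$, so that $f(2)=\theta g(x')$. If $\eta\le1/2$, then $T(x')\le nx/(3\ell)\le n/3$ and $(x'-s)/2\ge\ell\ge n/2$. So $f(2)<0$ in this case, and it is enough to prove \eqref{e:sign} without the factor $\eta$. We have $x'-\la_+\ge\ell\ge t\omega/2$, so Proposition \ref{p:right} applies at $x'$. Denote the corresponding objects by $\hat\theta,\hat\delta,\hat\cg$. Then $\theta\le3\hat\theta$ and $\hat\theta g(x')\le\hat\delta(0)$. The function $g(x')$ is increasing in the points on $\hat\cg=\{\la_1\le(\la_++x')/2\}$, and $\P(\hat\cg)\ge1/2$. By FKG for $\P(\,\cdot\mid\hat\cg)$,
\[
\E_xf(2)_+^{2p}\le\E\big[f(2)_+^{2p}\mid\hat\cg\big]\le C\,\E\big[|\hat\delta(0)|^{2p}\mathbf 1_{\hat\cg}\big]\le C .
\]

Now let $A=-\varphi'(0)=\sum r_i/\zeta_i^2$ and $V=U(N+U)$; both are bounded random variables. We have $A=N(1-\gamma)-\delta'(0)\le\eta N+U$. In the disc $|w-1|\le3/2$ we have $|w-\zeta_i|\asymp|\zeta_i|$. Also $(1+\zeta_i)/\zeta_i=(x-\la_i)/(c-\la_i)\le\eta$. So for $w,w'$ in this disc,
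\[
|\varphi'(w)|\le CA,\qquad|f(w)|\le C(N+U),\qquad|\cd_w\varphi(w')|\le C\eta A .
\]
Put $Z=\Pi(w)-\Pi(0)$. Then $H(w)-H(0)=Z+O(A)$. Applying $\cd_w$ or $\cd_0$ to $Z$ or $\bar Z$ gives at most $C\eta A(N+U)\le C(\eta^2N^2+\eta V)$. With $F=Z^{p/2-1}\bar Z^{p/2}$ in \eqref{e:loopleft}, H\"older's inequality yields
\[
\|Z\|_p\le C\big(\eta N+\|U\|_p+(\eta\|V\|_p)^{1/2}\big).
\]
By Cauchy's formula on $|w-1|=3/2$ and \eqref{e:sign}, the same bound holds for $\|Y\|_p$. We have $V\le CY$ by Lemma \ref{l:stability}, $U\le V/N$, and $N$ is large. Therefore
\[
\|V\|_p+\|Y\|_p\le C\eta N,\qquad\|U\|_p\le C\eta .
\]

Finally, $f+f_0=-2Nw+O(U+N|w|^2)$ for $|w|\le1/4$, with an absolute constant. So there are absolute $r,\vep>0$ such that $|f+f_0|\ge Nr$ on $|w|=r$ whenever $U\le\vep N$. In that case $|\delta|\le C|\Pi|/N\le C(Y+U^2)/N$ on this circle. If $U>\vep N$, then $|\delta|\le C(N+U)\le CU$ there. The maximum principle completes the proof.
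\end{proof}

We next evaluate \eqref{e:dleft}. Solving \eqref{e:loopleft} for the term containing $2f_0\delta$ gives
\begin{equation}\label{e:recleft}
\begin{aligned}
\E_x[\delta(w)F]=\frac{1+\theta w}{2NwR(w)}\,\E_x\Big[&\kappa\big((1+w)\varphi'(w)-\varphi'(0)\big)F-h^{-1}(\cd_w-\cd_0)F\\
&+\Big(\frac{1+w}{1+\theta w}\delta(w)^2-\delta(0)^2\Big)F\Big].
\end{aligned}
\end{equation}
Each of the three terms in the bracket vanishes at $w=0$. Write $\varphi=\varphi_0+\delta$, where $\varphi_0$ is deterministic and $\varphi_0'=f_0'+\gamma N$. Direct expansion gives
\begin{gather*}
R(w)=1+\frac{1+\gamma^2}2w-\frac{\xi^2}8w^2+\cdots,\qquad\varphi_0'(0)=-N(1-\gamma),\\
(1+w)\varphi_0'(w)-\varphi_0'(0)=N\Big(\gamma(1-\gamma)w-\Big(\frac\xi2-\frac{3\xi^2}8\Big)w^2+\cdots\Big).
\end{gather*}
Take $F=1$ in \eqref{e:recleft}. By Proposition \ref{p:left}, $\E_x\delta(w)=\mu(w)+O(\eta/N)$ on $|w|=r/2$, and hence inside, where
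\[
\mu(w)=\frac{\kappa(1+\theta w)}{2NwR(w)}\big((1+w)\varphi_0'(w)-\varphi_0'(0)\big).
\]
In particular,
\[
\mu(0)=\frac\kappa2\gamma(1-\gamma),\qquad\mu'(0)=\frac\kappa2\Big(\gamma(1-\gamma)\Big(\theta-\frac{1+\gamma^2}2\Big)-\frac\xi2+\frac{3\xi^2}8\Big).
\]
Now take $F=\delta(0)$. By \eqref{e:Dleft}, $(\cd_w-\cd_0)F=-w\,\psi[w,0,0,0]$, and the coefficient of $w^3$ in $(1+w)\varphi_0$ is $N\xi^2/8$. In the same way we get
\[
\E_x\delta(0)^2=\mu(0)^2+\frac{\xi^2}{16h}+O(\eta/N).
\]
Adding up, and using $h\kappa^2=\nu+1$,
\begin{equation}\label{e:meanleft}
h\,\E_x\big[\delta(0)^2+\kappa\varphi'(0)\big]=-(h-1)(1-\gamma)N-\frac{\nu\xi^2}{16}+\frac{\nu+1}4\gamma(1-\gamma)(2\theta-1-3\gamma^2)+O\Big(\frac\eta N\Big).
\end{equation}

\subsection{Laguerre ensemble}
\begin{proof}[\textbf{Proof of Theorem \ref{t:left}}]
Write $\partial=x\,d/dx$. Differentiating $2c+a=x+2s$ and $a=xd^2/c^2$ gives $\partial c=c\xi/2$ and $\partial a=a\gamma^2=c(\gamma^2-\theta)$. Therefore
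\[
\partial\log(c-x)=1-\frac{1+\gamma^2}{2\theta},\qquad\partial\log(c-a)=\gamma^2+\frac{\gamma^2(1-3\gamma^2)}{2\theta},\qquad\partial\log(x-a)=\frac{\gamma^2}\theta .
\]
It follows that
\[
\partial\log\Xi=-\frac{3\xi^2}{2\theta},\qquad\partial\log(1+\gamma)=\frac{\gamma(1-\gamma)(2\theta-1-3\gamma^2)}{4\theta}.
\]
Also $\partial I_-=-K$ and $\partial J=-2(1-\gamma)N/\theta$. Let $W(x)=\log(\P(\la_1\le x)/\Phi_-(x))$. Comparing with \eqref{e:dleft} and \eqref{e:meanleft}, and using \eqref{e:Nleft},
\[
W'(x)=O\Big(\frac\eta{\theta xN}\Big)=O\Big(\frac1{\ell N}\Big)=O\big(\omega^{-1}t^{-5/2}\big).
\]
Since $t$ increases as $x$ decreases, we may integrate from $0$ to get
\begin{equation}\label{e:W}
W(x)=W(0+)+O(t^{-3/2}).
\end{equation}

It remains to show that $W(0+)=O(1/n)$. Let $x\to0$ with $n,m$ fixed. Selberg's integral \cite{F10} states that
\[
\int_{[0,1]^n}\prod_iy_i^{h(d+1)-1}\prod_{i<j}|y_i-y_j|^{\beta}\,dy=\prod_{j=1}^n\frac{\Gamma(h(d+j))\,\Gamma(1+h(j-1))\,\Gamma(1+hj)}{\Gamma(1+h(m+j-1))\,\Gamma(1+h)} .
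\]
Together with \eqref{e:Z} and \eqref{e:stirling}, it gives
\[
\lim_{x\to0}\log\frac{\P(\la_1\le x)}{(hx)^{hnm}}=\sum_{j=0}^{n-1}\log\frac{\Gamma(1+hj)}{\Gamma(1+h(m+j))}=\chi_\beta+G(n)+G(m)-G(s)+O(1/n).
\]
As $x\to0$, the differences $c-s$, $1-\gamma$ and $K-nm$ vanish at least linearly in $x$, and $1-a/x\to4nm/s^2$. So $\Xi\to(nm/s)^2$, and the following quantities are finite:
\begin{align*}
a_2&=\lim_{x\to0}\big(I_-(x)+nm\log x\big)+\tfrac12\big(n^2\log n+m^2\log m-s^2\log s+3nm\big),\\
a_1&=\tfrac{1-h}2\big(J(0+)+n\log n+m\log m-s\log s\big).
\end{align*}
Substituting the definition of $G$, we find
\[
W(0+)=ha_2+a_1+O(1/n).
\]
The quantities $a_2$ and $a_1$ are defined for all real $n,m>0$ and are symmetric in $(n,m)$. Scaling $(n,m,x)$ by a common factor shows that they are homogeneous of degrees $2$ and $1$. Fix a large $t$ and a ratio $m/n\ge1$, and let $n\to\infty$. By \eqref{e:RRV} and Lemma \ref{l:det}(ii), $W(x)$ stays bounded. By \eqref{e:W}, so does $ha_2+a_1$. Hence $a_2$ and $a_1$ vanish identically, and $W(0+)=O(1/n)$.
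\end{proof}

\subsection{Hermite ensemble}
Let $m\to\infty$ as in Section \ref{s:hermite}. In the rescaled variable, $m^{-1/2}(z-x)q(z)/\sigma(z)$ converges locally uniformly to its Hermite counterpart, which has a unique maximiser. So $\gamma$ and $\Xi$ converge to their Hermite counterparts, and so do $I_-$ and $J$ by bounded convergence. This gives the Hermite case of Theorem \ref{t:left}.\qed

\section{Moderate deviations and Tracy--Widom tails}\label{s:TW}
\begin{proof}[\textbf{Proof of Corollary \ref{c:moderate}}]
Combine Theorems \ref{t:right} and \ref{t:left} with Lemma \ref{l:det}(ii). In the given range $n^{-1}\le t^{-3/2}$, and $t^{1/2}n^{-1/3}$ is the geometric mean of $t^{-3/2}$ and $t^{5/2}n^{-2/3}$.
\end{proof}

Letting $n\to\infty$ already gives Theorem \ref{t:TW} for $k=1$. For the later terms we iterate the loop equations. In the setting of Section \ref{s:left}, write $\langle F\rangle=\E_xF$, and again let $\delta_j$ be the Taylor coefficients of $\delta$ at $0$.

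\begin{lemma}\label{l:allorders}
In the setting of either Section \ref{s:right} or Section \ref{s:left}, let $F$ be a monomial in the $\delta_j$. There are polynomials $e_{j,F}$, depending only on $\beta$, $F$ and the setting, such that for every $k\ge0$ and large $t$,
\[
\langle F\rangle=\sum_{j=0}^{k-1}e_{j,F}(\theta,\gamma)N^{-j}+O(N^{-k}).
\]
\end{lemma}
\begin{proof}
The case $k=0$ follows from Propositions \ref{p:right} and \ref{p:left}. In \eqref{e:recright} or \eqref{e:recleft} write $\varphi=\varphi_0+\delta$, where $\varphi_0'=f_0'+\gamma N$. Neither equation involves the constant term of $\varphi_0$. The Taylor coefficients of $\varphi_0'/N$ and $1/R$ are polynomials in $\gamma$. Extracting the coefficient of $w^j$ therefore gives
\[
\langle\delta_jF\rangle=\langle F_1\rangle+N^{-1}\langle F_2\rangle+O(N^{-k}).
\]
Here $F_1$ collects the terms that carry a factor $N$ inside the expectation. Both $F_1$ and $F_2$ are polynomials in $\theta$, $\gamma$ and finitely many $\delta_i$, and the degree of $F_1$ in the $\delta_i$ is at most that of $F$. Since $\langle1\rangle=1+O(N^{-k})$, the lemma follows by induction on $k$ and, for fixed $k$, on the degree.
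\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t:TW}}]
Take $m=n$. Let $W_n(t)$ be $\log(\tilde\rho/\rho_0)$ at $x=\la_++t\omega$ for the right tail, and $W(x)$ at $x=\la_+-t\omega$ for the left tail. Insert Lemma \ref{l:allorders} into \eqref{e:dright} or \eqref{e:dleft}. The terms without negative powers of $N$ are those already absorbed into $\rho_0$ and $\Phi_-$. So there are polynomials $e_j$ with
\[
\frac{\theta x}\omega\,W_n'(t)=\sum_{j=1}^{k-1}e_j(\theta,\gamma)N^{-j}+O(N^{-k}).
\]
As $n\to\infty$, locally uniformly in $t$, we have $\theta,\gamma\to0$. The pair $(\theta x/\omega,N)$ tends to $(t,t^{3/2})$ on the right and to $(t/2,(t/2)^{3/2})$ on the left. By \eqref{e:density} and Theorem \ref{t:left}, $W_n(t')=O(t'^{-3/2}+n^{-1})$. Integrate from $t$ to $t'$, let $n\to\infty$, and then let $t'\to\infty$. We obtain constants $c_j$ such that, locally uniformly in large $t$,
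\[
\limsup_{n\to\infty}\Big|W_n(t)-\sum_{j=1}^{k-1}c_jt^{-3j/2}\Big|\le Ct^{-3k/2}.
\]

For the left tail, \eqref{e:RRV} and Lemma \ref{l:det}(ii) now give the theorem at continuity points of the limit law, and hence everywhere by monotonicity. For the right tail, $\omega\rho_0(\la_++t\omega)\to\beta\sqrt t\,F_+(t)$ locally uniformly. Using \eqref{e:rhotilde}, and applying \eqref{e:RRV} to bounded intervals, we get
\[
\P(TW_\beta>t)=\int_t^\infty\beta\sqrt y\,F_+(y)\exp\Big(\sum_{j=1}^{k-1}c_jy^{-3j/2}+O(y^{-3k/2})\Big)dy .
\]
Repeated integration by parts in the variable $y^{3/2}$ gives the stated expansion.
\end{proof}

\end{document}
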